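# The fundamental groups of symplectically hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kędra proved that the fundamental group of a closed symplectically hyperbolic manifold is non-amenable. We determine exactly which groups occur. Apart from surface groups of genus at least two, they are the finitely presented groups carrying a weakly bounded class $a\in H^2(\Gamma;\mathbb R)$ with $a^2\ne0$. We also determine, in every dimension, the fundamental groups of closed symplectically aspherical manifolds. Both results follow from a theorem that represents homology classes by symplectic manifolds with prescribed fundamental group and prescribed symplectic class.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold with fundamental group $\Gamma$. It is *symplectically aspherical* if $\omega$ is exact on the universal cover. Equivalently, $[\omega]$ lies in the subspace $H^2(\Gamma;\mathbb R)\subset H^2(M;\mathbb R)$. It is *symplectically hyperbolic* if $\omega$ has a bounded primitive on the universal cover.

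A class in $H^2(\Gamma;\mathbb R)$ is *weakly bounded* [NR, FS] if it is represented by a cocycle $c:\Gamma^2\to\mathbb R$ with $\sup_g|c(g,h)|<\infty$ for each $h$.

### Previous results

**Restrictions.** Kędra [K] proved that symplectic forms with bounded class are hyperbolic, and that the fundamental group of a symplectically hyperbolic manifold is non-amenable. Brunnbauer and Kotschick [BK] extended the non-amenability theorem to all nonzero hyperbolic classes on finite complexes. In degree two, hyperbolicity is equivalent to weak boundedness (see [FS] and Lemma 6.1). Ascari and Milizia [AM] found a finitely presented group with a weakly bounded class of degree two that is not bounded.

**Realisation.** Gompf [Go] realised every finitely presented group by a symplectic 4-manifold, but without asphericity. Kędra [K] realised $\Gamma\times\pi_1(\Sigma_g)$, $g\geq2$, by a symplectically hyperbolic 4-manifold whenever $\Gamma$ is finitely presented and has a nonzero bounded class of degree two. Various families of groups were realised by symplectically aspherical manifolds in [IKRT], and the abelian ones were classified in [KRT1]. The general problem is Question 6.1 of the survey [KRT2]. Proposition 6.2 there records the necessary condition $a^2\neq0$ in dimension at least four.

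**Domination.** Fine and Panov [FP] proved that every closed oriented manifold of even dimension receives a map of positive degree from a symplectic manifold. Their theorem prescribes neither the symplectic class nor the fundamental group.

### New results

**Theorem A.**

1. A group is the fundamental group of a closed symplectically hyperbolic manifold of positive dimension if and only if it is either the group of a closed oriented surface of genus at least two, or a finitely presented group with a weakly bounded real class $a$ of degree two such that $a^2\ne0$.
2. Let $\Gamma$ be finitely presented, $n\ge2$ and $a\in H^2(\Gamma;\mathbb R)$. If $n\ge3$, assume that $a$ is rational. There is a closed symplectically hyperbolic $2n$-manifold with $\pi_1=\Gamma$ and $[\omega]=a$ if and only if $a$ is weakly bounded and $a^n\ne0$.

This replaces the non-amenability theorem by a necessary and sufficient condition. It follows from a general realisation theorem.

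**Theorem B.** Let $X$ be a connected CW complex with finitely presented fundamental group, and let $n\ge2$. Let $a\in H^2(X;\mathbb R)$ and $z\in H_{2n}(X;\mathbb Q)$ satisfy $\langle a^n,z\rangle>0$. If $n\ge3$, assume that $a$ is rational. Then there are a closed connected symplectic $2n$-manifold $(M,\omega)$ and a map $f:M\to X$ such that

- $f$ induces an isomorphism on $\pi_1$;
- $f^*a=[\omega]$;
- $f_*[M]$ is a positive multiple of $z$.

Theorem B also answers Question 6.1 of [KRT2].

**Corollary C.** For $n\ge2$, a group $\Gamma$ is the fundamental group of a closed symplectically aspherical $2n$-manifold if and only if it is finitely presented and $a^n\ne0$ for some $a\in H^2(\Gamma;\mathbb R)$.

**Corollary D.**

1. If $\Gamma$ is the group of a closed symplectically hyperbolic manifold of dimension at least four, then so is every finitely presented group that retracts onto $\Gamma$. Examples are $\Gamma*\Lambda$ and $\Gamma\times\Lambda$ for any finitely presented $\Lambda$.
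2. For $n\geq 2$, a word-hyperbolic group is the group of a closed symplectically hyperbolic $2n$-manifold if and only if it has a real class $a$ of degree two with $a^n\neq0$.
3. In every dimension $2n\ge4$ there is a closed symplectically hyperbolic manifold on which no nonzero real cohomology class of positive degree is bounded. In particular, its simplicial volume is zero.

We do not know whether the rationality assumption for $n\geq3$ can be removed. It does not affect Theorem A(1) or the corollaries.

### Method

The proof of Theorem B has two independent parts. In §§2–3 we realise $a$ and $z$ by a symplectic surface bundle. This uses the Dold–Thom theorem and the stable homology theorem of Galatius and Randal-Williams.

In §§4–5 we correct the fundamental group. We perform surgery on a disc bundle over the manifold, using the cobordisms of Eliashberg and Murphy. We then return to the original dimension by taking a Donaldson hypersurface that avoids the concave boundary.

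We repeatedly use Thom's theorem that a positive multiple of any rational homology class is represented by a closed oriented smooth manifold.

## 2. Domination by surface bundles

In this section $N$ is a closed connected oriented $2n$-manifold with $n\geq2$, and $m=2n-2$. We fix a Hermitian line bundle $L\to N$ whose class $a=c_1(L)$ satisfies $\langle a^n,[N]\rangle>0$.

**Lemma 2.1.** There exist

- a closed connected oriented $m$-manifold $B$;
- a Hermitian line bundle $H\to B$ whose class $\beta=c_1(H)$ satisfies $\langle\beta^{n-1},[B]\rangle>0$;
- smooth maps $\sigma_1,\dots,\sigma_d:B\to N$ and isometries $\varphi_i:H\to\sigma_i^*L$;
- an integer $r\geq1$,

such that, in rational cohomology,
$$
\sum_i\sigma_i^*y=\begin{cases}0&\text{if $\deg y$ is odd},\\ r\,\langle y\,a^{n-j},[N]\rangle\,\beta^j&\text{if }\deg y=2j\le m.\end{cases}\tag{1}
$$

*Proof.* Let $K=\mathbb{CP}^{n-1}$, with hyperplane bundle $H_0$. Let $R\to K$ be the bundle whose fibre over $x$ consists of the pairs $(v,\varphi)$, where $v\in N$ and $\varphi:(H_0)_x\to L_v$ is a complex linear isometry. This fibre is a copy of the unit circle bundle $P$ of $L$, so it is connected.

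Let $V\subset N$ be a closed oriented submanifold dual to $a$. Since $\dim V=m$, we have $L|_V\cong p^*H_0$ for a map $p:V\to K$. Its degree is $\delta=\langle a^n,[N]\rangle$. By general position we take $p$ piecewise linear and finite-to-one. The isomorphism defines a lift $\iota:V\to R$ of $p$.

Write $\mathbb Z_d[P]$ for the degree $d$ component of the free abelian topological group on $P$. By additivity of local degrees,
$$
c(x)=\sum_{v\in p^{-1}(x)}\deg_v(p)\,\iota(v)
$$
is a continuous section of the bundle over $K$ with fibre $\mathbb Z_\delta[P]$. The connectivity of the inclusion of the symmetric power $SP^d(P)\to\mathbb Z_d[P]$ tends to infinity with $d$; see [DT] and [DP, §12]. Hence, for large $r$ and $d=r\delta$, the section $rc$ is homotopic to a section $c'$ of $R^d_K/\mathfrak S_d\to K$. Here $R_K^d$ is the $d$-fold fibre product.

Triangulate the quotient map $R_K^d\to R_K^d/\mathfrak S_d$ equivariantly, and pull it back along a simplicial approximation of $c'$. The result is a compact polyhedron $K'$ with a $\mathfrak S_d$-action and quotient $K$. By transfer, $H_m(K';\mathbb Q)\to H_m(K;\mathbb Q)$ is onto. So some closed connected oriented $m$-manifold $B$ maps to $K'$ with positive degree over $K$.

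Smooth the composite $B\to R^d_K$. It gives a map $q:B\to K$ of positive degree, maps $\sigma_i:B\to N$, and isometries from $H=q^*H_0$ to $\sigma_i^*L$. The map $b\mapsto\sum_i\sigma_i(b)\in\mathbb Z[N]$ is homotopic to $r\,\bar c\circ q$, where $\bar c(x)=\sum_{v\in p^{-1}(x)}\deg_v(p)\,v$.

It remains to prove (1). In degree zero it says that $d=r\delta$. For $k>0$, represent $y\in H^k(N;\mathbb Z)$ by a map to a topological abelian group of type $K(\mathbb Z,k)$. Extend this map additively to $\mathbb Z[N]$ and compose with $\bar c$. We obtain a class $T(y)\in H^k(K;\mathbb Z)$ with
$$
\sum_i\sigma_i^*y=r\,q^*T(y).
$$
The sum therefore vanishes for odd $k$, and is a multiple of $\beta^j$ for $k=2j$.

For $k=m$, represent $y|_V$ by a map that is zero outside finitely many small discs on which $p$ is injective. Counting these discs with signs gives
$$\langle T(y),[K]\rangle=\langle y,[V]\rangle=\langle ya,[N]\rangle.$$
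This proves (1) in degree $m$. To find the coefficient in degree $2j<m$, apply this case to $ya^{n-1-j}$ and use $\sigma_i^*a=\beta$. ∎

The conclusion of Lemma 2.1 survives pulling back along a map $B'\to B$ of positive degree. It also survives repeating the whole list of the $\sigma_i$ several times, which multiplies $r$ accordingly.

We now state the result we need from [GRW]. Let $Y$ be a connected manifold, and let $C$ be a nonempty closed oriented 1-manifold with a map to $Y$. Put
$$
\mathcal M=\coprod_S\operatorname{Map}^{\rm onto}_\partial(S,Y)/\!\!/\operatorname{Diff}_\partial(S).
$$
Here $S$ runs over the compact connected oriented surfaces with boundary $C$. The maps extend the given map on $C$ and are onto on $\pi_1$, and $/\!\!/$ denotes the homotopy quotient.

The Pontryagin–Thom construction assigns to $C$ a point $[C]$ of $\Omega^{\infty-1}(MTSO(2)\wedge Y_+)$. It maps $\mathcal M$ to the space $\Pi$ of paths from the base point to $[C]$. Gluing on $([0,1]\times C)\#T^2$, mapped to $Y$ through its collapse onto $C$, defines a self-map of $\mathcal M$ and a compatible self-equivalence of $\Pi$. These constructions are natural under homeomorphisms of $Y$ that respect the map from $C$.

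**Stable homology theorem** (Galatius–Randal-Williams). *If $\mathcal M\neq\emptyset$, the induced map of mapping telescopes $\mathcal M_\infty\to\Pi_\infty$ is an isomorphism on integral homology.*

This is [GRW, Theorem 1.5] for surfaces with tangential structure $BSO(2)\times Y\to BO(2)$. The map is the one described after that theorem, using [GMTW]. The theorem does not require $Y$ to be simply connected.

**Lemma 2.2.** Let $Q\to B$ be a smooth bundle with closed connected fibre over a closed connected oriented $m$-manifold. Let $\gamma_1,\dots,\gamma_d:B\times S^1\to Q$, $d\geq 1$, be smooth maps over $B$ with
$$
\sum_i(\gamma_i)_*[B\times S^1]=0\quad\text{in }H_{m+1}(Q;\mathbb Q).
$$
After repeating the list of the $\gamma_i$, and pulling back along a map of positive degree from a closed connected oriented $m$-manifold $B'$, the following holds. There is a smooth bundle $E^0\to B'$ of compact connected oriented surfaces, with oriented fibrewise boundary $\coprod_i B'\times S^1$, such that the $\gamma_i$ extend to a fibre-preserving map $E^0\to Q$ that is onto on the fundamental groups of the fibres.

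*Proof.* Let $Y$ be the fibre of $Q$. The family of loops defines a section of the bundle over $B$ with fibre $\Omega^{\infty-1}(MTSO(2)\wedge Y_+)$. The circles are parametrised, hence framed. So the section lifts to the bundle with fibre $\Omega^{\infty-1}(\mathbb S^{-2}\wedge Y_+)$.

By the Pontryagin–Thom theorem, homotopy classes of sections of this last bundle form a bordism group. Its cycles are closed $(m+1)$-manifolds $Z\to Q$ with a stable isomorphism between $TZ$ and the pullback of $TB$. This group is a stable homotopy group of the Thom spectrum of an oriented virtual bundle over $Q$. By Serre's theorem and the Thom isomorphism, taking fundamental classes identifies it rationally with $H_{m+1}(Q;\mathbb Q)$. Our section therefore has finite order. After repeating the list, we may assume that it is null-homotopic.

Let $C=\coprod_iS^1$. Replace $Q$ by $Q\times S^3$, and use a fixed embedding $C\to S^3$ as the second component of the loops. That embedding is null-homotopic, so the section remains null-homotopic. Now $C$ is embedded in every fibre. By isotopy extension, the structure group reduces to the group of diffeomorphisms of the new fibre $Y$ that fix $C$ pointwise.

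This group acts on $\mathcal M_\infty$ and $\Pi_\infty$. We obtain a map of associated bundles $\mathcal M_{\infty,B}\to\Pi_{\infty,B}$ over $B$, and the null-homotopy is a section of $\Pi_{\infty,B}$.

Restricting the null-bordism to a fibre shows that $C$ bounds an oriented surface in $Y$. Adding handles makes that surface connected and $\pi_1$-surjective, so $\mathcal M\neq\emptyset$. By the stable homology theorem and comparison of Serre spectral sequences, $\mathcal M_{\infty,B}\to\Pi_{\infty,B}$ is a homology isomorphism. Hence
$$H_m(\mathcal M_{\infty,B};\mathbb Q)\to H_m(B;\mathbb Q)$$
is onto.

A preimage of $[B]$ comes from a finite stage of the telescope. Represent a multiple of it by a closed oriented manifold, take a component $B'$ of nonzero degree over $B$, and orient it so that this degree is positive. The map from $B'$ to the bundle with fibre $\mathcal M$ classifies the required $E^0$ and its map to $Q$. ∎

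**Proposition 2.3.** There are a closed connected oriented $m$-manifold $B$, a class $\beta\in H^2(B;\mathbb Z)$ with $\langle\beta^{n-1},[B]\rangle>0$, an oriented bundle $\pi:E\to B$ whose fibre $F$ is a closed connected surface, and a map $h:E\to N$, with the following properties.

1. The bundle $E$ contains $d\geq1$ disjoint trivial disc subbundles $B\times D_i$, and
$$h^*a=\pi^*\beta+u,\qquad\text{where } u=\sum_i\operatorname{PD}[B\times\{0_i\}].$$
2. The map $h$ has positive degree, and $\pi_1(F)\to\pi_1(N)$ is onto.
3. If $n=2$, then $h_*[F]$ is a positive multiple of $a\cap[N]$ in rational homology.

*Proof.* Take the data of Lemma 2.1. Let $Q\to B\times N$ be the unit circle bundle of $\operatorname{Hom}(H,L)$, and regard $Q$ as a bundle over $B$. Put
$$
\gamma_i(b,\zeta)=(b,\sigma_i(b),\zeta\varphi_i(b)),\qquad\zeta\in S^1\subset\mathbb C.
$$
This parametrises the preimage in $Q$ of the graph of $\sigma_i$.

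By (1) and the Künneth formula, the sum of these graphs is rationally Poincaré dual in $B\times N$ to
$$
r\sum_{j=0}^{n-1}\beta^j a^{n-j}.
$$
On $Q$ we have $a=\beta$. So this class pulls back to $rn\beta^n$, which is zero because $\dim B=2n-2$. Thus Lemma 2.2 applies. We keep the notation $B,\beta,d,r$ after the repetition and base change.

Cap off $E^0$ with copies $B\times D_i$ of $B\times\{|\zeta|\le1\}$ to get $E$. Orient the fibres so that the discs have their complex orientation. Define $h$ on $E^0$ as the composite $E^0\to Q\to N$, and on $B\times D_i$ as $\sigma_i$.

The map to $Q$ is a unit section of $\operatorname{Hom}(\pi^*H,h^*L)$ over $E^0$. It extends over $B\times D_i$ as $\zeta\varphi_i$. Its zero set gives the formula in property 1.

Since $u^2=0$ and $\beta^n=0$, we have
$$\langle h^*a^n,[E]\rangle=nd\,\langle\beta^{n-1},[B]\rangle>0.$$
So $\deg h>0$. Surjectivity on $\pi_1$ comes from Lemma 2.2.

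Finally let $n=2$ and $y\in H^2(N;\mathbb Q)$. Multiplying the formula in property 1 by $h^*y$ and using (1) gives
$$
\deg h\cdot\langle ay,[N]\rangle=\langle\beta,[B]\rangle\big(\langle y,h_*[F]\rangle+r\langle ay,[N]\rangle\big).
$$
So $h_*[F]$ is a multiple of $a\cap[N]$. The multiple is positive because $\langle a,h_*[F]\rangle=d$. ∎

## 3. Symplectic domination with a prescribed class

Thurston's construction [T] gives symplectic forms on surface bundles with small fibres. The next two lemmas remove the smallness condition in the cases we need.

**Lemma 3.1.** Let $\pi:E\to B$ be an oriented bundle of closed connected surfaces with $d\geq1$ disjoint trivial disc subbundles $B\times D_i$. Define $u$ as in Proposition 2.3. If $B$ is closed and $\omega_B$ is a symplectic form on it, then $\pi^*[\omega_B]+u$ contains a symplectic form inducing the bundle orientation.

*Proof.* On the model fibre $F$, choose a nonnegative 2-form $\mu_F$ supported in the interiors of the $D_i$, with integral one on each. It defines a closed form $\mu$ on $E$ that represents $u$. Choose an area form $\omega_F=\mu_F+d\eta$ on $F$.

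Choose local trivialisations $\psi_j:\pi^{-1}(U_j)\to F$ that are standard on the discs, and a partition of unity $\chi_j$ on $B$ subordinate to the $U_j$. Put
$$
\tau=\mu+d\sum_j(\chi_j\circ\pi)\,\psi_j^*\eta.
$$
Then $\tau$ represents $u$ and is positive on the fibres. On $B\times D_i$ it is the pullback of $\omega_F|_{D_i}$.

For $0<\varepsilon<1$, the closed form
$$\pi^*\omega_B+\varepsilon\tau+(1-\varepsilon)\mu$$
has the required class. On $B\times D_i$ it is a product symplectic form. Elsewhere it equals Thurston's form $\pi^*\omega_B+\varepsilon\tau$, which is symplectic for small $\varepsilon$. ∎

The next lemma is needed only for irrational classes. The idea of making a bundle flat by adding handles to its base is taken from Kotschick and Morita [KM].

**Lemma 3.2.** Let $F\to E\xrightarrow{\pi}B$ be an oriented bundle whose base and fibre are closed connected oriented surfaces. Let $w\in H^2(E;\mathbb R)$ satisfy $\langle w,[F]\rangle>0$ and $\langle w^2,[E]\rangle>0$. After pulling back along a suitable degree one map $q:B'\to B$, the class $w$ contains a symplectic form inducing the bundle orientation.

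*Proof.* Represent $w$ by a closed form $\tau$ that is positive on the fibres [T]. Fix a disc $\Delta\subset B$. The complement of a disc retracts to a graph. So there is a smooth self-map of $B$, homotopic to the identity, that has rank at most one outside $\Delta$ and is constant along radii near $\partial\Delta$. Pull back by this map. We may then assume that $\tau^2=0$ outside $\pi^{-1}(\Delta)$, and that near $\partial\Delta$ a lift of the radial vector field lies in $\ker\tau$.

The $\tau$-orthogonal complements of the fibres form a connection. Trivialise $E|_\Delta$ by radial parallel transport. The radial homotopy formula gives $\tau=\omega_F+d\kappa$, where $\kappa$ vanishes on vertical and radial vectors. Near $\partial\Delta$ the form $\kappa$ is independent of the radius, so there
$$\kappa=(H_\theta+b(\theta))\,d\theta,$$
where each $H_\theta$ is a function of mean zero on $F$.

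Parallel transport around $\partial\Delta$ defines an element of the universal cover of $\operatorname{Ham}(F,\omega_F)$. That group is perfect [Ba], so the element is a product of commutators. Hence the connection along the boundary extends to a flat Hamiltonian connection on $\Delta'\times F$, for some compact oriented surface $\Delta'$ with one boundary circle.

Write this connection as a 1-form $\kappa'$ on $\Delta'$ with values in the functions of mean zero, equal to $H_\theta\,d\theta$ near the boundary. If locally $\kappa'=A_1\,dx_1+A_2\,dx_2$, then
$$
(\omega_F+d\kappa')^2=2\big((\partial_1A_2-\partial_2A_1)\,\omega_F-d_FA_1\wedge d_FA_2\big)\wedge dx_1\wedge dx_2.
$$
Up to sign, the bracket is $\omega_F$ times the mean zero Hamiltonian of the curvature. It therefore vanishes.

Replace $\Delta$ by $\Delta'$ to form $B'$. Let $q$ send $\Delta'$ to $\Delta$ and be the identity elsewhere, including a collar of $\partial\Delta'$. The forms $\tau$ and $\omega_F+d\kappa'$ glue to a closed form $\tau'$ on $q^*E$. It is positive on the fibres and satisfies $\tau'^2=0$.

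Extend $b(\theta)\,d\theta$ to a 1-form $b'$ on $\Delta'$. Then $\kappa'-q^*\kappa+b'$ vanishes near the boundary, and so does $db'$. It follows that
$$q^*w=[\tau']+c\,\pi^*[\omega_{B'}]$$
for some $c\in\mathbb R$, where $\omega_{B'}$ is an area form of total area one. Squaring gives $\langle w^2,[E]\rangle=2c\langle w,[F]\rangle$, so $c>0$. The form $\tau'+c\,\pi^*\omega_{B'}$ has square $2c\,\tau'\wedge\pi^*\omega_{B'}>0$, as required. ∎

**Theorem 3.3.** Let $N$ be a closed connected oriented $2n$-manifold, $n\geq1$, and let $a\in H^2(N;\mathbb R)$ satisfy $\langle a^n,[N]\rangle>0$. If $n\geq3$, assume that $a$ is rational. Then there are a closed connected symplectic $2n$-manifold $(M,\omega)$ and a $\pi_1$-surjective map $f:M\to N$ of positive degree with $f^*a=[\omega]$.

*Proof.* For $n=1$ take $M=N$.

For rational $a$ we use induction on $n$. After scaling, $a$ is integral, and we apply Proposition 2.3. By induction there is a map $B'\to B$ of positive degree under which $\beta$ pulls back to the class of a symplectic form. Let $M$ be the pullback of $E$ to $B'$, and apply Lemma 3.1. The map $M\to N$ is $\pi_1$-surjective because its restriction to a fibre is.

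For $n=2$ and real $a$, choose a rational class $a'$ so close to $a$ that $a'^2$ and $aa'$ are positive on $[N]$. Apply Proposition 2.3 to a positive integral multiple of $a'$. By properties 2 and 3, the class $w=h^*a$ satisfies the hypotheses of Lemma 3.2. ∎

Applying Theorem 3.3 to $N\#\mathbb{CP}^n$ recovers the theorem of Fine and Panov.

## 4. Closed hypersurfaces in manifolds with concave boundary

Let $(W,\Omega)$ be a compact connected symplectic manifold of dimension $2n+2$ with nonempty boundary. Let $\mathcal L\to W$ be a Hermitian line bundle with a unitary connection of curvature $-2\pi i\Omega$, and let $J$ be an $\Omega$-compatible almost complex structure.

Assume that near $\partial W$ there are a unit section $t$ of $\mathcal L$, a real 1-form $\lambda$, and a collar coordinate $\rho\ge0$ with $\partial W=\{\rho=0\}$, such that
$$
\nabla t=-2\pi i\lambda\,t,\qquad d\rho\circ J=-\lambda.\tag{2}
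$$
The first condition implies $d\lambda=\Omega$. The second can be arranged whenever the Liouville field of $\lambda$ points inward. Indeed, we then have $\lambda=(1+\rho)\alpha$ on a collar, for a contact form $\alpha$. We choose $J$ to preserve $\ker\alpha\cap\ker d\rho$ and to send $(1+\rho)\partial_\rho$ to the Reeb field.

**Theorem 4.1.** For all large $k$ there is a section $s_k$ of $\mathcal L^k$, transverse to zero, whose zero set $D_k$ is a closed submanifold of the interior of $W$. Moreover:

1. the tangent spaces of $D_k$ are within $O(k^{-1/2})$ of $J$-complex hyperplanes;
2. on $\partial W$, the section $s_k$ is homotopic to $t^k$ through nowhere vanishing sections;
3. up to homotopy, $W$ is obtained from $D_k$ by attaching cells of dimension at least $n+1$.

We add to a Donaldson section a holomorphic term that is very large at the boundary. This is suggested by the Giroux–Mohsen construction of open books [Gi]. The index estimate in the last step follows Donaldson [D].

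All norms below refer to the metric $g_k=k\,\Omega(\cdot,J\cdot)$. Call a sequence of sections $\sigma=\sigma_k$ of $\mathcal L^k$ *$C$-controlled* if
$$
|\sigma|,\ |\nabla\sigma|,\ |\nabla^2\sigma|\le C,\qquad|\bar\partial\sigma|,\ |\nabla\bar\partial\sigma|\le Ck^{-1/2}.
$$
We use the following consequence of Mohsen's relative version of the Donaldson–Auroux theorem ([Mo], §1 and §2.2 of the arXiv version).

**Transversality theorem** (Mohsen). *Let $Y$ be a closed submanifold of an almost Kähler manifold, not necessarily compact, that carries a line bundle $\mathcal L$ with curvature as above. Given $C,\varepsilon>0$ there is $\eta>0$ such that, for large $k$, any $C$-controlled section can be changed by an $\varepsilon$-controlled one so that*
$$\max\big(|\sigma|,\,|(\nabla\sigma)|_{TY}|\big)\ge\eta\quad\text{on }Y.$$
*If $Y$ is a real hypersurface, the same holds with $TY\cap JTY$ in place of $TY$.*

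*Proof of Theorem 4.1.* Let (2) hold on the collar $0\le\rho\le3\delta$. Put $Y=\{\rho=\delta\}$ and $\xi=\ker d\rho\cap\ker\lambda$. Along $Y$ we have $\xi=TY\cap JTY$.

*Step 1: a transverse section.* Extend the data to a slightly larger open manifold $W^+$. The double of a compact neighbourhood of $W$ embeds in $W^+\times\mathbb C$ as a closed submanifold of dimension $2n+2$ containing $W\times\{0\}$. Apply the transversality theorem to this submanifold, and restrict the resulting section to $W^+\times\{0\}$. Then apply the theorem to $Y\subset W^+$ with small $\varepsilon$.

We obtain constants $C,\eta>0$ and $C$-controlled sections $\sigma$ such that
$$
\max(|\sigma|,|\nabla\sigma|)\ge\eta\ \text{ on }W,\qquad\max(|\sigma|,|(\nabla\sigma)|_\xi|)\ge\eta\ \text{ on }Y.\tag{3}
$$

*Step 2: the boundary term.* On the collar put $e=\exp(-2\pi k(\rho-\delta))\,t^k$. Then
$$\nabla e=-2\pi k\,(d\rho+i\lambda)\,e.$$
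By (2), the form $d\rho+i\lambda$ is complex linear and has kernel $\xi$. Hence $\bar\partial e=0$ and $(\nabla e)|_\xi=0$. Also, $|\nabla e|$ is comparable to $\sqrt k\,|e|$, with constants independent of $k$.

Fix a cutoff $\chi(\rho)$ equal to $1$ for $\rho\le2\delta$ and to $0$ near $3\delta$. Set $s=\sigma+\chi e$. For $\rho\geq2\delta$, the section $\chi e$ and its first two derivatives are exponentially small. Therefore
$$
|\bar\partial s|+|\nabla\bar\partial s|=O(k^{-1/2})\quad\text{on }W.\tag{4}
$$
We claim that, for large $k$,
$$
\max(|s|,|\nabla s|)\ge\eta/2\quad\text{on }W.\tag{5}
$$
Outside $\{\rho\le2\delta\}$ this follows from (3). At a point with $\rho\leq2\delta$ there are three cases.

- If $|\nabla e|\le\eta/2$, then $|e|=O(k^{-1/2})$. The first inequality in (3) gives (5).
- If $|\nabla e|\ge C+\eta$, then $|\nabla s|\ge\eta$.
- Otherwise $|e|$ is comparable to $k^{-1/2}$, so $|\rho-\delta|=O(k^{-1}\log k)$. The point is then at $g_k$-distance $O(k^{-1/2}\log k)$ from $Y$. The second inequality in (3) and the $C^2$ bound on $\sigma$ give $\max(|\sigma|,|(\nabla\sigma)|_\xi|)\ge\eta-o(1)$ at the point. Since $e=o(1)$ and $(\nabla e)|_\xi=0$, (5) follows.

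Along $\partial W$ we have $|e|=\exp(2\pi k\delta)$, so $\sigma/e$ and its derivative are exponentially small there. Thus $s$ does not vanish on $\partial W$, assertion 2 holds, and $|s|$ increases strictly in the outward direction. Transversality and assertion 1 follow from (4) and (5).

*Step 3: Morse theory.* On $W\setminus D_k$ put $\phi=\log|s|^2$. Write $\nabla s=(A+A')s$, with $A$ of type $(1,0)$ and $A'$ of type $(0,1)$. Then $d(A+A')=-2\pi ik\Omega$ and $d\phi=2\operatorname{Re}(A+A')$. Consequently
$$
d(d\phi\circ J)=4\pi k\Omega+4\,d\operatorname{Im}A'.
$$

At a critical point of $\phi$ we have $A=-\overline{A'}$, so $|\nabla s|=O(k^{-1/2})$ by (4). Then $|s|\ge\eta/2$ by (5). Since $A'=\bar\partial s/s$, (4) gives $|dA'|=O(k^{-1/2})$ at this point. Hence, for every nonzero tangent vector $v$ there,
$$
\operatorname{Hess}\phi(v,v)+\operatorname{Hess}\phi(Jv,Jv)=-d(d\phi\circ J)(v,Jv)=-(4\pi+o(1))|v|^2<0.
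$$
A subspace on which the Hessian is nonnegative therefore contains no complex line, and has dimension at most $n+1$. So the Hessian has at least $n+1$ negative eigenvalues.

The critical set is a compact subset of the interior of $W\setminus D_k$. A $C^2$-small perturbation near it makes $\phi$ Morse, with all indices at least $n+1$. Very negative sublevel sets, together with $D_k$, are tubular neighbourhoods of $D_k$. The gradient points outward along $\partial W$, so the boundary contributes no cells. This proves assertion 3. ∎

## 5. Correcting the fundamental group

We use two flexibility theorems.

- Every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure [BEM].
- Let a connected almost symplectic cobordism of dimension greater than four join two nonempty contact manifolds, with overtwisted negative end. Then it admits a Liouville cobordism structure inducing the given contact structures [EM, Theorem 1.1].

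**Theorem 5.1.** Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\ge4$. Let $f:M\to X$ be a $\pi_1$-surjective map to a connected CW complex with finitely presented fundamental group. Suppose that $[\omega]=f^*a$ for some $a\in H^2(X;\mathbb R)$. Then there are a closed connected symplectic $2n$-manifold $(M_1,\omega_1)$ and a map $f_1:M_1\to X$ inducing an isomorphism on $\pi_1$, such that $[\omega_1]=f_1^*a$ and $(f_1)_*[M_1]=k\,f_*[M]$ for some integer $k>0$.

*Proof. Step 1: reductions.* The kernel of $f_*$ on $\pi_1$ is normally generated by finitely many disjoint embedded circles $\gamma_i$. Choose disjoint closed tubular neighbourhoods $O_i$, and put $O=\bigcup O_i$. Up to homotopy, $f$ factors through the space obtained from $M$ by collapsing each $O_i$ to a point. That space has the same fundamental group as $X$. We may therefore assume that it is $X$, and that $f$ is the quotient map.

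Now $H^2(X;\mathbb R)=H^2(M,O;\mathbb R)$. Fix closed forms vanishing on $O$ that represent a basis. For a rational class $a'$ close to $a$, the difference $a-a'$ is represented by a small closed form $\nu$ vanishing on $O$. If $a'$ is close enough, then $\omega'=\omega-\nu$ is symplectic and has a compatible almost complex structure $J_M$ with
$$
|\nu(v,J_Mv)|\le\tfrac14\,\omega'(v,J_Mv).\tag{6}
$$
Multiply all these forms and classes by a common positive integer; this is undone at the end. We may then assume that $a'$ is the real Chern class of a Hermitian line bundle $L_X$ on $X$. The bundle $L=f^*L_X$ has a distinguished trivialisation over each $O_i$, up to a constant. Give $L$ a unitary connection of curvature $-2\pi i\omega'$.

*Step 2: the disc bundle.* Let $p:U\to M$ be the disc bundle $\{v\in L:|v|^2\le\frac12\}$. Off the zero section $M$, the bundle $p^*L$ has the unit section $t=v/|v|$. Define a real 1-form $\alpha$ there by $\nabla t=-2\pi i\alpha\,t$. Then $d\alpha=p^*\omega'$, and $|v|^2\alpha$ extends smoothly across $M$. Put
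$$
\lambda=(1-|v|^2)\alpha,\qquad\Omega'=p^*\omega'-d(|v|^2\alpha),\qquad\nabla'=\nabla+2\pi i|v|^2\alpha.
$$
The form $\Omega'$ is the direct sum of $(1-|v|^2)\,p^*\omega'$ on the horizontal spaces and a positive area form on the fibres. So it is symplectic. The connection $\nabla'$ has curvature $-2\pi i\Omega'$. Off $M$ we have $\Omega'=d\lambda$ and $\nabla't=-2\pi i\lambda t$. The Liouville field points inward along $\partial U$.

Let $J$ be the lift of $J_M$ on the horizontal spaces. On the fibres, let it be a compatible complex structure chosen so that (2) holds near $\partial U$. By (6), the closed form $\Omega=\Omega'+p^*\nu$ tames $J$.

*Step 3: surgery.* The hypersurface $\{|v|^2=\frac14\}$ has contact form $\alpha$. Over $O_i$ it is identified with $O_i\times S^1$ by the distinguished trivialisation. Approximate $\gamma_i\times\{1\}$ in the $C^0$ topology by an embedded isotropic loop $\hat\gamma_i$. Then $\int_{\hat\gamma_i}\lambda=0$, and $t$ has winding number zero along $\hat\gamma_i$ in the distinguished trivialisation.

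By the isotropic neighbourhood theorem, a neighbourhood of $\hat\gamma_i$ in $(U,\Omega')$ is symplectomorphic to a neighbourhood of $S^1\times\{0\}$ in $T^*S^1\times\mathbb C^n$. The latter carries the Liouville form
$$\lambda_0=x\,d\theta+\tfrac12\sum_j(x_j\,dy_j-y_j\,dx_j).$$
The form $\lambda_0-\lambda$ is closed and has zero period. So it equals $d\psi$ near $\hat\gamma_i$, for a function $\psi$ supported in a slightly larger neighbourhood. Replace $\lambda$ by $\lambda+d\psi$ and $t$ by $\exp(-2\pi i\psi)\,t$. The relation $\nabla't=-2\pi i\lambda t$ is preserved.

Choose a small round tube $V_i\cong S^1\times D^{2n+1}$ about $\hat\gamma_i$ on which $\lambda=\lambda_0$. We take it to lie over the interior of $O_i$, away from $M$ and $\partial U$. The Liouville field points out of $V_i$.

Let $C_i$ be $[0,1]\times\partial V_i$ with a 2-handle attached to $\{0\}\times\partial V_i$ along $S^1\times\{\mathrm{pt}\}$. It is a simply connected cobordism of dimension $2n+2\ge6$. Its positive end is $\partial V_i$, and its negative end is nonempty. The almost complex structure of the collar extends over the handle, since $SO(2n+2)/U(n+1)$ is simply connected.

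By [BEM], the negative end has an overtwisted contact structure in the induced formal class. By [EM], $C_i$ is a Liouville cobordism with positive end $(\partial V_i,\ker\lambda_0)$. Scale its Liouville form by a small constant and add a piece of the symplectisation, so that the contact form on the positive end is exactly $\lambda_0|_{\partial V_i}$. We can then glue to form
$$
W=\Big(U\setminus\bigcup_i\operatorname{int}V_i\Big)\cup\bigcup_iC_i.
$$
The forms $\lambda$ and $\Omega'=d\lambda$ extend over the $C_i$. The Liouville field points inward along all of $\partial W$.

Extend $p^*L$ to a bundle $\mathcal L\to W$ by using, on each $C_i$, the trivial bundle with frame $t$ and connection $d-2\pi i\lambda$. Extend $J$ over the $C_i$ so that it is $\Omega'$-compatible and satisfies (2). Extend $p^*\nu$ by zero. Then $\Omega=\Omega'+p^*\nu$ tames $J$ on all of $W$.

*Step 4: the topology of $W$.* The map $f\circ p$ is constant near each $V_i$, so it extends by constants to a map $\Phi:W\to X$. Removing the $V_i$ from $U$ does not change $\pi_1$, and gluing in $C_i$ kills $\gamma_i$. Thus $\Phi$ induces an isomorphism on $\pi_1$.

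The bundles $\mathcal L$ and $\Phi^*L_X$ agree outside the $C_i$. They are extended over $C_i$ using $t$ and the distinguished trivialisation, respectively. These two trivialisations are homotopic on $\partial V_i\cong S^1\times S^{2n}$, because the winding number is zero. Hence $\mathcal L\cong\Phi^*L_X$ and $[\Omega']=\Phi^*a'$. By excision, the extension of $p^*\nu$ by zero represents $\Phi^*(a-a')$. Therefore $[\Omega]=\Phi^*a$.

*Step 5: the hypersurface.* Apply Theorem 4.1 to $(W,\Omega',J,\mathcal L)$. For large $k$, put
$$M_1=D_k,\qquad\omega_1=\Omega|_{D_k},\qquad f_1=\Phi|_{D_k}.$$
Since $\Omega$ tames $J$ and $W$ is compact, assertion 1 shows that $\omega_1$ is symplectic and induces the orientation of $D_k$ as a zero set. Since $n+1\ge3$, assertion 3 shows that $D_k$ is nonempty and connected, and that $\pi_1(D_k)\to\pi_1(W)$ is an isomorphism.

Finally, $t$ is a nowhere vanishing section of $\mathcal L$ over $W\setminus M$ that winds once positively around $M$. So $[M]$ is Lefschetz dual to the relative Chern class $c_1(\mathcal L,t)\in H^2(W,\partial W)$. By assertion 2, $[D_k]$ is dual to $k\,c_1(\mathcal L,t)$. Thus $[D_k]=k[M]$ in $H_{2n}(W)$, and $(f_1)_*[M_1]=k\,f_*[M]$. ∎

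## 6. Proofs of the main results

**Proof of Theorem B.** Represent a positive multiple of $z$ by a map $N\to X$ from a closed oriented manifold. Take the connected sum of the components of $N$ and of finitely many copies of $S^1\times S^{2n-1}$, the latter mapped through $S^1$ to generators of $\pi_1(X)$. This makes $N$ connected and the map $\pi_1$-surjective, without changing the homology class. Apply Theorem 3.3 to the pullback of $a$ to $N$. Then apply Theorem 5.1 to the composite $M\to N\to X$. ∎

The next lemma is known (see [FS]). We include a short proof.

**Lemma 6.1.** A closed 2-form $\omega$ on a closed connected manifold with fundamental group $\Gamma$ has a bounded primitive on the universal cover if and only if $[\omega]$ is a weakly bounded class in $H^2(\Gamma;\mathbb R)$.

*Proof.* Under either condition the lift of $\omega$ has a primitive $\eta$. For $g\in\Gamma$ choose a function $u_g$ with $du_g=g^*\eta-\eta$. The constants
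$$c(g,h)=u_g\circ h+u_h-u_{gh}$$
form a cocycle representing $[\omega]$, up to a conventional sign. Changing the $u_g$ by constants produces every cocycle in this class.

If $\eta$ is bounded, normalise $u_g(x_0)=0$. Then
$$|c(g,h)|=|u_g(hx_0)|\le2\|\eta\|_\infty\operatorname{dist}(x_0,hx_0),$$
so $c$ is weakly bounded.

Conversely, suppose that $c$ is weakly bounded. Choose a smooth compactly supported function $\chi$ with $\sum_h\chi\circ h^{-1}=1$. Put $\eta'=\eta-d\sum_h(\chi u_h)\circ h^{-1}$. Substituting the definition of $c$ gives
$$g^*\eta'=\eta'+\sum_hc(g,h)\,d(\chi\circ h^{-1}).$$
On a compact fundamental domain only finitely many $h$ contribute. The right side is therefore bounded there, uniformly in $g$. Hence $\eta'$ is a bounded primitive. ∎

**Proof of Theorem A.** In (2), necessity follows from Lemma 6.1 and $[\omega]^n\ne0$. Conversely, if $a^n\ne0$, there is $z\in H_{2n}(\Gamma;\mathbb Q)$ with $\langle a^n,z\rangle>0$. Apply Theorem B to $X=K(\Gamma,1)$. If $a$ is weakly bounded, the resulting form is hyperbolic by Lemma 6.1.

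For (1), a closed oriented surface is symplectically hyperbolic exactly when its genus is at least two [K]. In dimension at least four we have $[\omega]^2\neq0$, so the condition on $a$ is necessary. It is sufficient by (2) with $n=2$. ∎

**Proof of Corollary C.** Necessity is clear. Since $\Gamma$ is finitely presented, $H^2(\Gamma;\mathbb R)$ is finite-dimensional and the rational classes are dense in it. For fixed $z$, the condition $\langle a^n,z\rangle>0$ is open. So we may take $a$ rational and apply Theorem B. ∎

**Proof of Corollary D.** (1) Pullback along a retraction is injective on cohomology and preserves weak boundedness. Apply Theorem A.

(2) Every class of degree two on a word-hyperbolic group is bounded [NR]. Take $a$ rational as in the preceding proof, and apply Theorem A.

(3) Ascari and Milizia [AM] prove that the group
$$
G=\langle a_1,t_1,a_2,t_2,b\mid[t_1,a_1]=[t_2,a_2]=b,\ [t_1,b]=[t_2,b]=1\rangle
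$$
has a finite two-dimensional classifying space, and an integral class $\alpha\in H^2(G;\mathbb R)$ that is weakly bounded but not bounded.

The second homology of the presentation complex has rank three and surjects onto $H_2(G)$. The last two relators give two independent torus classes in it. Weakly bounded classes vanish on tori, by Lemma 6.1 and [K, Proposition 1.9]. So the space of weakly bounded classes has dimension at most one, and is spanned by $\alpha$. It follows that no nonzero class in $H^2(G;\mathbb R)$ is bounded.

By duality [Gr], the $\ell^1$-seminorm vanishes on $H_2(G;\mathbb R)$. It always vanishes on $H_1$. The Künneth formula and the estimate $\|x\times y\|_1\le\mathrm{const}\cdot\|x\|_1\|y\|_1$ show that it vanishes on $H_j(G^n;\mathbb R)$ for all $j>0$. Thus $G^n$ has no nonzero bounded class of positive degree.

The class $a=\sum_{i=1}^n\mathrm{pr}_i^*\alpha$ on $G^n$ is rational and weakly bounded, and $a^n=n!\,\alpha\times\dots\times\alpha\ne0$. Theorem A gives a closed symplectically hyperbolic $2n$-manifold $M$ with fundamental group $G^n$. By Gromov's mapping theorem [Gr], every bounded class on $M$ is the pullback of a bounded class on $G^n$. In positive degree it is therefore zero. ∎
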